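# Limit profiles and a universal mixing bound for the interchange process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove cutoff and determine the total variation limit profile of the interchange process on every sequence of weighted graphs that satisfies a one-particle mixing condition. The class includes the adjacent transposition shuffle, tori and boxes of any dimension, and the hypercube. The proof truncates the spectral expansion, following Teyssier and Nestoridi–Olesker-Taylor. To control the discarded terms, we show that any comparison of one-particle Dirichlet forms lifts to the interchange process at the cost of a factor 180. This answers a question of Hermon and Salez. It also proves Oliveira's conjectured bound $O(t_{\rm rel}\log n)$ for the full interchange process on every weighted graph.

## 1. Introduction

Let $V$ be a set of $n\ge2$ sites with symmetric rates $c_{xy}\ge0$ that form a connected graph. Place a distinct card on each site, and swap the cards at $x$ and $y$ at rate $c_{xy}$. This is the *interchange process* $(\sigma_t)$ on $S_n$, started at the identity. Let $F_t(\sigma)=n!\,\mathbb P(\sigma_t=\sigma)$ be its density with respect to the uniform law $\pi$, and let $d(t)=\frac12\mathbb E_\pi|F_t-1|$.

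A single card has heat kernel $p_t=e^{-tQ}$, where the Laplacian $Q$ is defined by $\langle u,Qu\rangle=\sum_{x<y}c_{xy}(u(x)-u(y))^2$. Let $0=\gamma_0<\gamma_1\le\dots\le\gamma_{n-1}$ be its eigenvalues. Put
$$t_{\rm rel}=\frac1{\gamma_1},\qquad t_{\rm unif}=\inf\Big\{t\ge0:\max_xp_t(x,x)\le\frac2n\Big\},\qquad a(t)^2=n\sum_{j\ge1}e^{-2\gamma_jt}.$$
Every graph satisfies $t_{\rm unif}\le t_{\rm rel}\log n$.

### Previous results

*Cutoff and profiles.* On the complete graph, cutoff is due to Diaconis and Shahshahani [DS] and the Poissonian profile to Teyssier [T]. Lacoin [L] proved cutoff on the path, matching Wilson's lower bound [W]. Tang and Yang [TY] extended this to inhomogeneous rates. Defant [D] proved cutoff on the cycle, with window $O(n^2\log\log n)$. Jiang [J] found the profile of the Rudvalis shuffle, and his trace estimate also gives the sharp $\chi^2$ upper bound on the cycle. On the hypercube, Hermon and Salez [HS2] found the order of the mixing time. To my knowledge, cutoff was open on the hypercube and on tori of dimension at least two, and the profile was open on the path.

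More is known for the exclusion process, in which the labels are forgotten. Chen [C] found its profile on tori of fixed dimension. Hermon, Kozma and Salez [HKS] proved cutoff when $n\max_xp_{ut_{\rm rel}}(x,x)=O(1)$ for each $u>0$. That condition forces $t_{\rm unif}=O(t_{\rm rel})$, and they leave the hypercube open.

*General graphs.* Oliveira [O] conjectured that the interchange process mixes as fast as independent walkers, up to a universal constant. For the full deck this means $t_{\rm mix}=O(t_{\rm rel}\log n)$. Hermon and Salez [HS1, HS2] asked for a stronger statement, a comparison of Dirichlet forms with the complete graph at cost $O(t_{\rm rel})$. Alon and Kozma [AK] obtained a comparison which, on regular graphs, has the one-particle mixing time in place of $t_{\rm rel}$. Alon [A] recently derived Oliveira's bound from a conjectured spectral inequality.

### New results

Let $\Phi$ be the standard normal distribution function.

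**Theorem 1.** Consider any sequence of weighted graphs with $n\to\infty$ and
$$t_{\rm unif}\le 10^{-9}\,t_{\rm rel}\log n.\tag{1}$$
Then
$$\sup_{t\ge0}\Big|d(t)-\big(2\Phi(a(t)/2)-1\big)\Big|\longrightarrow0.$$
In particular there is cutoff, with window $O(t_{\rm rel})$, at the time $t_*$ defined by $a(t_*)=1$. This time satisfies $0\le t_*-\frac12t_{\rm rel}\log n\le\frac12t_{\rm unif}$.

No symmetry or degree bound is assumed. Some hypothesis is necessary, since the profile on the complete graph is not Gaussian.

**Corollary 2.** Give the edges rate one, and consider either

- the torus $(\mathbb Z/\ell\mathbb Z)^k$ with $\ell\ge3$, where $\gamma_1=2-2\cos(2\pi/\ell)$ and $m:=2k$; or
- the box $\{1,\dots,\ell\}^k$ with $\ell\ge2$, where $\gamma_1=2-2\cos(\pi/\ell)$ and $m:=k$.

Let $\ell,k$ vary in any way such that $n=\ell^k\to\infty$. Then for every $c\in\mathbb R$,
$$d\Big(\frac{\frac12\log(mn)+c}{\gamma_1}\Big)\longrightarrow2\Phi\big(\tfrac12e^{-c}\big)-1.$$

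For adjacent transpositions this time is $\pi^{-2}n^2(\frac12\log n+c+o(1))$. For the hypercube $\{0,1\}^k$ it is $\frac14(k\log2+\log k)+\frac c2$.

Let $\tau_{xy}$ be the transposition of $x$ and $y$. For a symmetric matrix $M$ with zero row sums, define
$$\Delta(M)=-\sum_{x<y}M_{xy}(I-\tau_{xy}).$$
The interchange process has generator $-L$, where $L=\Delta(Q)$. An inequality between such group algebra elements means an inequality of quadratic forms in every orthogonal representation.

**Theorem 3.** If two weighted Laplacians on $V$ satisfy $Q'\le Q$ as quadratic forms, then $\Delta(Q')\le180\,\Delta(Q)$.

**Corollary 4.** On every connected weighted graph,
$$\max_\sigma|F_t(\sigma)-1|\le\exp\big(n^2e^{-t/(360\,t_{\rm rel})}\big)-1.$$
In particular $t_{\rm mix}(1/4)\le360\,t_{\rm rel}(2\log n+1)$.

The worst-case mixing time of $k$ independent walkers is at least of order $t_{\rm rel}\log k$. So, by projection, Corollary 4 gives Oliveira's conjecture for $k\ge n^\varepsilon$ labelled particles, with a constant $O(1/\varepsilon)$. We do not treat $k=n^{o(1)}$. Nor do we prove cutoff on graphs violating (1), such as random regular graphs.

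### Method

The *level* of a partition $\lambda\vdash n$ is $n-\lambda_1$. Let $F_{t,r}$ be the component of $F_t$ spanned by matrix coefficients of the irreducible representations of level $r$. Write $d_\lambda$ for the dimension of $\lambda$, and put
$$Z_r(T)=\sum_{\lambda_1=n-r}d_\lambda\operatorname{Tr}_\lambda e^{-TL}.$$
Plancherel's formula gives $\mathbb E_\pi F_{t,r}^2=Z_r(2t)$. The triangle and Cauchy–Schwarz inequalities then give
$$\Big|d(t)-\tfrac12\mathbb E_\pi\Big|\sum_{r=1}^MF_{t,r}\Big|\Big|\le\tfrac12\Big(\sum_{r>M}Z_r(2t)\Big)^{1/2}.\tag{2}$$
This is the approximation lemma of Nestoridi and Olesker-Taylor [NO], which extends that of [T], with the error kept in $L^2$. Their applications use explicit spectra. Here the spectrum of $L$ is unknown, and we estimate both terms of (2) from one-particle information.

The smoothing inequality (4) comes from [AK, HS2, HKS]. Jiang [J] uses Lemma 5 for a weighted cycle. He also combines a short-time trace bound with a rough gap at large levels, and uses a sharp $L^2$ bound to identify a profile. Random exposure of cards is used in [D]. The main new ingredients are a Hilbert space embedding (Lemma 6), a decoupling of slow modes (§4.2), and an entropy bound that needs no block geometry (Lemma 8).

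## 2. Preliminaries

### Cited inequalities

We use four published results. Matrix norms without a subscript are operator norms, and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. Vector norms use counting measure.

**Octopus inequality** [CLR]. Fix $x$ and weights $w_y\ge0$ for $y\neq x$. With all sums over sites other than $x$,
$$\Big(\sum_yw_y\Big)\sum_yw_y(I-\tau_{xy})\ge\sum_{y<z}w_yw_z(I-\tau_{yz}).$$

**Araki–Yamagami inequality** [AY]. For real matrices of the same shape,
$$\|(XX^\top)^{1/2}-(YY^\top)^{1/2}\|_{\rm HS}\le\sqrt2\,\|X-Y\|_{\rm HS}.$$

**Hoeffding's theorem** [H]. Let $w$ be $n\times n$ matrices with zero row and column sums. If $\max|w_{xy}|\to0$ and $\|w\|_{\rm HS}^2/n\to a^2>0$, then $\sum_xw_{x,\sigma x}$ converges in law under $\pi$ to $N(0,a^2)$.

**Permanent inequality** [CLL]. For a nonnegative matrix $g$,
$$\mathbb E_\pi\prod_xg_{x,\sigma x}\le\prod_x\Big(\frac1n\sum_yg_{xy}^2\Big)^{1/2}.$$

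### Two consequences of the octopus inequality

For nonempty $S\subseteq V$, let $Q^S$ be the Laplacian of the electrically reduced network on $S$. It satisfies $\langle u,Q^Su\rangle=\langle\tilde u,Q\tilde u\rangle$, where $\tilde u$ is the harmonic extension of $u$ to $V$. Eliminating a site $x$ replaces its star by the conductances $c_{xy}c_{xz}/\sum_vc_{xv}$. Applying the octopus inequality once for each eliminated site gives, as in [CLR],
$$\Delta(Q^S)\le\Delta(Q).\tag{3}$$

Next let $W$ be a symmetric stochastic matrix. Apply the octopus inequality with $w_y=W_{xy}$, and add $W_{xx}\sum_{y\ne x}W_{xy}(I-\tau_{xy})$ to both sides. This gives
$$\sum_{y\ne x}W_{xy}(I-\tau_{xy})\ge\sum_{y<z}W_{xy}W_{xz}(I-\tau_{yz}),$$
where the right-hand sum is now over all pairs. Summing over $x$ yields $2\Delta(I-W)\ge\Delta(I-W^2)$. Hence the Laplacians $Q_s=(I-p_s)/s$ satisfy
$$\Delta(Q_{2s})\le\Delta(Q_s)\le\Delta(Q).\tag{4}$$
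The second inequality follows by iterating the first, since $Q_{s/2^j}\to Q$.

### Tensor spaces

The group $S_n$ acts diagonally on $\ell^2(V^r)=(\mathbb R^V)^{\otimes r}$. For a matrix $M$ on $V$, let $M^{(i)}$ be its action on coordinate $i$, and set $\Gamma(M)=\sum_iM^{(i)}$. Let $E$ be the projection of $\mathbb R^V$ onto the constants. Let $\Omega_r\subset V^r$ be the set of tuples with distinct entries. We view $\ell^2(\Omega_r)$ as a subspace of $\ell^2(V^r)$ by extending functions by zero.

Every Laplacian $Q$, with rates $c$, satisfies
$$\Delta(Q)\le\Gamma(Q)\quad\text{on }\ell^2(V^r),\tag{5}$$
$$\langle f,\Delta(Q)f\rangle\ge\langle f,\Gamma(Q)f\rangle-\sum_{x\in\Omega_r}f(x)^2\sum_{i\ne j}c_{x_ix_j}\quad\text{for }f\in\ell^2(\Omega_r).\tag{6}$$
For (5), commuting symmetric involutions satisfy $I-\prod_i\tau^{(i)}\le\sum_i(I-\tau^{(i)})$. For (6), jumps to empty sites contribute equally to the two forms. Jumps to occupied sites contribute exactly the subtracted term to the form of $\Gamma(Q)$. Swaps of two coordinates contribute a nonnegative amount to the form of $\Delta(Q)$.

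We use the following standard facts [S]. Write $\lambda^*$ for $\lambda$ with its first row removed.

- The representation $\ell^2(\Omega_r)$ contains exactly the irreducibles of level at most $r$. Those of level $r$ have multiplicity $d_{\lambda^*}$.
- At level $r$ we have $d_\lambda\le\binom nrd_{\lambda^*}$. Hence $\sum_{\lambda_1=n-r}d_\lambda^2\le n^{2r}/r!$.
- The sum of all transpositions acts on $\lambda$ as the scalar $\sum_i\binom{\lambda_i}2-\sum_j\binom{\lambda'_j}2$, which is at most $n(\lambda_1-1)/2$.

The last fact gives
$$\Delta(I-E)\ge r/2\quad\text{on level }r.\tag{7}$$

Let $\mathcal H_r$ be the level-$r$ part of $\ell^2(\Omega_r)$. Summing over one coordinate is an equivariant map from $\ell^2(\Omega_r)$ to $\ell^2(\Omega_{r-1})$, so it vanishes on $\mathcal H_r$. Thus $\mathcal H_r\subseteq(\mathbf 1^\perp)^{\otimes r}$. The first two facts also give
$$Z_r(T)\le\binom nr\operatorname{Tr}_{\mathcal H_r}e^{-TL}.\tag{8}$$

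**Lemma 5.** Let $M$ be symmetric and commute with $E$. If $L\ge\Gamma(M)-b$ as quadratic forms on $\mathcal H_r$, then
$$Z_r(T)\le\binom nre^{bT}\big(\operatorname{Tr}_{\mathbf 1^\perp}e^{-TM}\big)^r.$$

*Proof.* By min–max, the $j$th smallest eigenvalue of $L$ on $\mathcal H_r$ is at least the $j$th smallest eigenvalue of $\Gamma(M)-b$ on $(\mathbf 1^\perp)^{\otimes r}$. Now apply (8). ∎

## 3. The comparison theorem

Let $S_n$ act on real functions of colourings $\xi\in[n]^V$ by permuting the sites. The bijective colourings give a copy of the regular representation. So it suffices to prove Theorem 3 in $\ell^2([n]^V)$.

**Lemma 6.** Let $v\in\ell^2([n]^V)$ and $\rho(x,y)=\|v-\tau_{xy}v\|$, with $\rho(x,x)=0$. There is a map $\Psi$ from $V$ to a Euclidean space such that
$$\tfrac19\rho(x,y)^2\le\|\Psi(x)-\Psi(y)\|^2\le20\,\rho(x,y)^2\qquad\text{for all }x,y.$$

*Proof.* **Step 1: $\rho$ is a pseudometric.** We have $\rho(x,y)^2=2\langle v,(I-\tau_{xy})v\rangle$. The octopus inequality with two arms gives
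$$\rho(y,z)^2\le(1+\theta)\rho(x,y)^2+(1+\theta^{-1})\rho(x,z)^2\qquad(\theta>0).$$
Optimising over $\theta$ gives the triangle inequality.

**Step 2: a bipartition.** Put $m(x)=\min_{y\ne x}\rho(x,y)$. Take a minimum spanning tree for $\rho$, and let $V=A\sqcup B$ be its bipartition.

Each $x$ has a tree neighbour $x'$ with $\rho(x,x')=m(x)$. Indeed, let $y$ be a nearest point to $x$. The first edge on the tree path from $x$ to $y$ can be exchanged for $\{x,y\}$, so by minimality it is no longer than $m(x)$. Write $\{x,x'\}=\{\alpha(x),b(x)\}$, with $\alpha(x)\in A$ and $b(x)\in B$.

**Step 3: square roots of reduced density matrices.** For $x\in A$, arrange the entries of $v$ in a matrix $M_x(v)$. Its rows are indexed by $(\xi|_B,\xi(x))\in[n]^B\times[n]$, and its columns by $\xi|_{A\setminus\{x\}}$. Set
$$N_x=\big(M_x(v)M_x(v)^\top\big)^{1/2}.$$
All the matrices $N_x$ have the same index set $[n]^B\times[n]$.

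For $x,y\in A$, the matrices $M_y(v)$ and $M_x(\tau_{xy}v)$ agree up to relabelling the columns. The Araki–Yamagami inequality therefore gives
$$\|N_x-N_y\|_{\rm HS}\le\sqrt2\,\rho(x,y).\tag{9}$$

For $b\in B$, let $s_b$ be the permutation matrix on $[n]^B\times[n]$ that exchanges coordinate $b$ with the last coordinate. It does not depend on $x$, and $M_x(\tau_{xb}v)=s_bM_x(v)$. Hence
$$\rho(x,b)=\|(I-s_b)M_x(v)\|_{\rm HS}=\|(I-s_b)N_x\|_{\rm HS}.$$
It follows that
$$|\rho(x,b)-\rho(y,b)|\le2\|N_x-N_y\|_{\rm HS}\qquad(x,y\in A,\ b\in B).\tag{10}$$

**Step 4: the embedding.** Define $\Psi(x)=(N_{\alpha(x)},\,m(x)\delta_x)$, where $\delta_x\in\mathbb R^V$ is a coordinate vector. Fix $x\ne y$ and write $h=\|N_{\alpha(x)}-N_{\alpha(y)}\|_{\rm HS}$. Then
$$\|\Psi(x)-\Psi(y)\|^2=h^2+m(x)^2+m(y)^2.$$
Both $m(x)$ and $m(y)$ are at most $\rho(x,y)$, so $\rho(\alpha(x),\alpha(y))\le3\rho(x,y)$. By (9), $h^2\le18\rho(x,y)^2$. This proves the upper bound.

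By (10), $\rho(\alpha(y),b(x))\le\rho(\alpha(x),b(x))+2h=m(x)+2h$. Therefore
$$\rho(x,y)\le\rho(x,b(x))+\rho(b(x),\alpha(y))+\rho(\alpha(y),y)\le2m(x)+2h+m(y).$$
By Cauchy–Schwarz, the right side is at most $3\|\Psi(x)-\Psi(y)\|$. ∎

**Proof of Theorem 3.** Apply $Q'\le Q$ to each coordinate of $\Psi$. With sums over $x<y$,
$$\sum c'_{xy}\rho(x,y)^2\le9\sum c'_{xy}\|\Psi(x)-\Psi(y)\|^2\le9\sum c_{xy}\|\Psi(x)-\Psi(y)\|^2\le180\sum c_{xy}\rho(x,y)^2.$$
This says that $\langle v,\Delta(Q')v\rangle\le180\langle v,\Delta(Q)v\rangle$. ∎

**Proof of Corollary 4.** Take $Q'=\gamma_1(I-E)$ in Theorem 3 and use (7). This gives
$$L\ge\gamma_1r/360\quad\text{on level }r.\tag{11}$$
The transition matrix of the process minus the projection onto constants is positive semidefinite, with constant diagonal. Hence
$$\max_\sigma|F_t(\sigma)-1|=F_t({\rm id})-1=\sum_{r\ge1}Z_r(t)\le\sum_{r\ge1}\frac{n^{2r}}{r!}e^{-\gamma_1rt/360}.\qquad∎$$

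## 4. The error term

In Sections 4 and 5 we assume (1), rescale time so that $\gamma_1=1$, and take $n$ large. We fix $a\in(0,\infty)$ and times $t=t_n$ with $a(t)\to a$, and we write $T=2t$. Since $ne^{-T}\le a(t)^2\le n^2e^{-T}$,
$$\log n-O(1)\le T\le2\log n+O(1).$$

Set $K=10^4$. Let $\Pi$ be the spectral projection of $Q$ onto $[0,K]$. By (1),
$$\Pi(x,x)\le e^{Kt_{\rm unif}}p_{t_{\rm unif}}(x,x)\le2n^{-1+10^{-5}}\le\beta:=n^{-1+1/K}.\tag{12}$$
Consequently $|\Pi(x,y)|\le\beta$ and $\operatorname{rank}\Pi\le n^{1/K}$. This is the only use of (1).

**Proposition 7.** For each fixed $r$, $\limsup_nZ_r(T)\le a^{2r}/r!$. Moreover,
$$\lim_{M\to\infty}\limsup_n\sum_{r>M}Z_r(T)=0.$$

We prove this in three ranges of $r$.

### 4.1. Intermediate levels: $n^{1/5}<r\le n^{1-2/K}$

Put $s=1/10$ and $\eta=10^{-3}$. For $S\subseteq V$ let $U(S)=s^{-1}\sum_{y,z\in S,\,y\ne z}p_s(y,z)$. As quadratic forms, $p_s\le\Pi+e^{-sK}I$. Hence
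$$U(S)\le10|S|\big(|S|\beta+e^{-sK}\big)\le\eta|S|\qquad\text{whenever }|S|\le n^{1-2/K}.\tag{13}$$
By (4) and (6), $L\ge\Gamma(Q_s-\eta I)$ as forms on $\mathcal H_r$.

The matrix $Q_s-\eta I$ has eigenvalues $10(1-e^{-\gamma_j/10})-\eta$. These are at least $0.95$ for $j\ge1$, and at least $9$ when $\gamma_j>K$. So
$$\operatorname{Tr}_{\mathbf 1^\perp}e^{-T(Q_s-\eta I)}\le n^{1/K}e^{-0.95T}+ne^{-9T}\le n^{-0.9}.$$
Lemma 5 and $\binom nr\le(en/r)^r$ now give
$$Z_r(T)\le(en^{-1/10})^r.\tag{14}$$

### 4.2. Small levels: $r\le n^{1/5}$

Here we cannot afford to lose a constant factor in the low eigenvalues. Choose $s_0=2^{-j}s$, with $j$ an integer, such that $(\log n)^{-2}\le s_0\le2(\log n)^{-2}$. Put $R=Q_{s_0}-Q_s$. Then $R$ commutes with $\Pi$, and $\sum_{y\ne x}|R_{xy}|\le2/s_0$. By (4), $\Delta(R)\ge0$.

We work on $\ell^2(V^r)$. For $J\subseteq[r]$, let $\Delta_J(R)$ be $\Delta(R)$ with permutations acting only on the coordinates in $J$. Let $U_J$ be multiplication by $U(\{x_j:j\in J\})$. Put $B_J=\Delta_J(R)-U_J$ and $B=B_{[r]}$. By (13), (4) and (6),
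$$B_J\ge-\eta|J|\ \text{ on }\ell^2(V^r),\qquad L\ge\Gamma(Q_s)+B\ \text{ as forms on }\mathcal H_r.\tag{15}$$

**Claim.** For $i\in J$,
$$\big\|(B_J-B_{J\setminus i}-R^{(i)})\Pi^{(i)}\big\|\le\delta:=14r\sqrt\beta/s_0.\tag{16}$$

*Proof.* Summing over pairs $e=\{x,y\}$,
$$\Delta_J(R)-\Delta_{J\setminus i}(R)-R^{(i)}=\sum_eR_e\,(I-\tau_e^{(i)})(I-\tau_e^{J\setminus i}).$$
Multiply on the right by $\Pi^{(i)}$. View the result as a block matrix indexed by the values $z$ of the coordinates other than $i$.

On $\mathbb R^V$ we have $I-\tau_e=(\delta_x-\delta_y)(\delta_x-\delta_y)^\top$, so (12) gives $\|(I-\tau_e)\Pi\|\le3\sqrt\beta$. Row $z$ of the symmetric matrix $I-\tau_e^{J\setminus i}$ has $\ell^1$ norm at most 2, and it vanishes unless $e$ contains an entry of $z$. So in every block row and every block column, the norms of the blocks sum to at most $r\cdot(2/s_0)\cdot2\cdot3\sqrt\beta$. By Schur's test, the operator has norm at most $12r\sqrt\beta/s_0$.

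For fixed $z$, the operator $U_J-U_{J\setminus i}$ multiplies by a function $h(x_i)$ with $0\le h\le20\sum_{j\ne i}p_s(\cdot,z_j)$. Thus $\|h\|\le20r$, and
$$\|\operatorname{diag}(h)\Pi\|\le\|\operatorname{diag}(h)\Pi\|_{\rm HS}\le20r\sqrt\beta\le2r\sqrt\beta/s_0.$$
Adding the two bounds proves the claim. ∎

The operator $B_{[r]\setminus i}+R^{(i)}$ commutes with $\Pi^{(i)}$, so (16) gives $\|(I-\Pi^{(i)})B\Pi^{(i)}\|\le\delta$. Therefore the map
$$X\mapsto\Pi^{(i)}X\Pi^{(i)}+(I-\Pi^{(i)})X(I-\Pi^{(i)})$$
changes $B$ by at most $\delta$ in norm. These $r$ maps are contractions for the operator norm. Composing them gives
$$\Big\|B-\sum_{J\subseteq[r]}\Pi_JB\Pi_J\Big\|\le r\delta,\qquad\text{where }\Pi_J=\prod_{i\in J}(I-\Pi^{(i)})\prod_{i\notin J}\Pi^{(i)}.$$
Removing the coordinates outside $J$ one at a time, (16) also gives
$$\Big\|\Big(B-B_J-\sum_{i\notin J}R^{(i)}\Big)\Pi_J\Big\|\le r\delta.$$
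The $\Pi_J$ are mutually orthogonal projections that sum to $I$. Using $B_J\ge-\eta|J|$, we get
$$B\ge\sum_J\Pi_J\Big(\sum_{i\notin J}R^{(i)}-\eta|J|\Big)-2r\delta=\Gamma\big(R\Pi-\eta(I-\Pi)\big)-2r\delta.$$
By (15), $L\ge\Gamma(\widetilde Q)-2r\delta$ on $\mathcal H_r$, where
$$\widetilde Q=Q_{s_0}\Pi+(Q_s-\eta I)(I-\Pi).$$

The eigenvalues of $\widetilde Q$ are at least $\gamma_j-s_0K^2/2$ when $\gamma_j\le K$, and at least 9 otherwise. Since $s_0T\to0$, we have $n\operatorname{Tr}_{\mathbf 1^\perp}e^{-T\widetilde Q}\le a^2+o(1)$. Also $r\delta T=O(n^{2/5}\sqrt\beta\log^3n)\to0$. Lemma 5 gives, uniformly in $r\le n^{1/5}$,
$$Z_r(T)\le(1+o(1))\frac{(a^2+o(1))^r}{r!}.\tag{17}$$

### 4.3. Large levels: $r>n^{1-2/K}$

Write $H$ for Shannon entropy.

**Lemma 8.** Let $r>n^{1-2/K}$. Let $f\ge0$ be a unit vector in $\ell^2(\Omega_r)$, and put $\mathcal E=\langle f,Lf\rangle$. Then
$$H(f^2)\ge\Big[\Big(1-\frac6K\Big)r-\frac{4\log K}{K}\,\mathcal E\Big]\log n.$$

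*Proof.* Let $X=(X_1,\dots,X_r)$ have law $f^2$. Independently of $X$, let $S$ contain each site independently with probability $q$. Call label $i$ *hidden* if $X_i\in S$. Let $\mathcal G$ record $S$ and all pairs $(i,X_i)$ with $X_i\notin S$. For a hidden label $i$, define
$$u_i(x)=\mathbb P(X_i=x\mid\mathcal G)^{1/2}\qquad(x\in S),$$
and let $\tilde u_i$ be its harmonic extension to $V$. Sums involving $u_i$ are over hidden labels.

*Energy.* Fix a nonempty $S$. The possible values of $\mathcal G$ partition $\Omega_r$ into cells. Each cell is preserved by $\tau_{xy}$ for $x,y\in S$. Let $g$ be the normalised restriction of $f$ to a cell of positive probability. On that cell,
$$u_i(x)=\|g\mathbf 1_{\{X_i=x\}}\|,\qquad u_i(y)=\|(\tau_{xy}g)\mathbf 1_{\{X_i=x\}}\|.$$
The events $\{X_i=x\}$ are disjoint for different $i$. The reverse triangle inequality therefore gives
$$\sum_i(u_i(x)-u_i(y))^2\le\|g-\tau_{xy}g\|^2=2\langle g,(I-\tau_{xy})g\rangle.$$
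Sum against the conductances of $Q^S$, average over cells, use (3), and then average over $S$. We obtain
$$\mathbb E\sum_i\langle\tilde u_i,Q\tilde u_i\rangle\le2\mathcal E.\tag{18}$$
Also $\sum_iu_i(x)^2\le1$ on $S$. Harmonic extension is an average, so Jensen's inequality gives $\sum_i\tilde u_i(x)^2\le1$ on all of $V$. Thus $\sum_i\|\tilde u_i\|^2\le n$.

*Heavy sites.* Let $W_i=\{x\in S:u_i(x)^2>n^{-1+4/K}\}$, so that $|W_i|\le n^{1-4/K}$. Split $\tilde u_i=\Pi\tilde u_i+(I-\Pi)\tilde u_i$ and use (12):
$$\sum_{x\in W_i}u_i(x)^2\le2|W_i|\beta\|\tilde u_i\|^2+\frac2K\langle\tilde u_i,Q\tilde u_i\rangle.$$
By the definition of $W_i$,
$$H(u_i^2)\ge\Big(1-\frac4K\Big)\Big(1-\sum_{x\in W_i}u_i(x)^2\Big)\log n.$$
The expected number of hidden labels is $qr$. Together with (18), these bounds give
$$\mathbb E\sum_iH(u_i^2)\ge\Big(1-\frac4K\Big)\Big(qr-2n^{1-3/K}-\frac{4\mathcal E}K\Big)\log n.\tag{19}$$

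*Chain rule.* Let $h_i(q)$ be the average of $H(X_i\mid X_J)$, where $J$ contains each label other than $i$ independently with probability $1-q$. Order the labels by independent uniform times and apply the chain rule. This gives
$$H(X)=\int_0^1\sum_{i=1}^rh_i(q)\,dq.$$
Given $X$, each label is hidden independently with probability $q$. So the set $J$ of non-hidden labels is independent of $X$. The information $\mathcal G$ includes $(J,X_J)$, and conditioning reduces entropy. Hence the left side of (19) is at most $q\sum_{i=1}^rh_i(q)$.

Divide by $q$ and integrate over $[1/K,1]$:
$$H(X)\ge\Big(1-\frac4K\Big)\Big[\Big(1-\frac1K\Big)r-\Big(2n^{1-3/K}+\frac{4\mathcal E}K\Big)\log K\Big]\log n.$$
Since $n^{1-3/K}\le n^{-1/K}r$, the lemma follows for large $n$. ∎

Fix $z\in\Omega_r$. Consider the probability vector $g_u=e^{-uL/2}\delta_z$, and put
$$y(u)=-\log\|g_u\|^2=-\log\langle\delta_z,e^{-uL}\delta_z\rangle.$$
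For $f=g_u/\|g_u\|$ we have $y'(u)=\langle f,Lf\rangle$. Jensen's inequality gives $H(f^2)\le2\log\sum_xf(x)=y(u)$. So Lemma 8 implies
$$y+by'\ge(1-6/K)\,r\log n,\qquad b=\frac{4\log K}K\log n.$$
As $y(0)=0$, it follows that $y(u)\ge(1-e^{-u/b})(1-6/K)\,r\log n$. Take $u=\frac13\log n$ and sum over the at most $n^r$ states $z$. Since $e^{-K/(12\log K)}<1/K$,
$$\operatorname{Tr}_{\mathcal H_r}e^{-uL}\le\operatorname{Tr}_{\ell^2(\Omega_r)}e^{-uL}\le n^{7r/K}.$$
We have $T-u\ge\frac12\log n$ and $\binom nr\le(en^{2/K})^r$. By (8) and (11),
$$Z_r(T)\le\binom nr\,n^{7r/K}e^{-(T-u)r/360}\le\big(e\,n^{9/K-1/720}\big)^r.\tag{20}$$

Since $9/K<1/720$, the bounds (14) and (20) sum to $o(1)$. Together with (17), this proves Proposition 7. ∎

## 5. The main term

Define $A=e^{-tQ}(\Pi-E)$ and $w=nA$. The rows and columns of $w$ sum to zero. By (12),
$$\max|w_{xy}|\le n\beta e^{-t}=O(n^{1/K-1/2}),\qquad\frac{\|w\|_{\rm HS}^2}n=n\sum_{0<\gamma_j\le K}e^{-T\gamma_j}\to a^2.\tag{21}$$
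The limit holds because the omitted eigenvalues contribute at most $n^2e^{-KT}$.

Let $G_r(\sigma)$ be the $r$th elementary symmetric polynomial in the $n$ numbers $w_{x,\sigma x}$. Let $N$ be a standard normal variable. Define the Hermite polynomials by $e^{zx-z^2/2}=\sum_r{\rm He}_r(x)z^r/r!$.

**Lemma 9.** For fixed $M$, the vector $(G_r)_{r\le M}$ converges under $\pi$ to $(a^r{\rm He}_r(N)/r!)_{r\le M}$, in law and with all moments. In particular $\mathbb E_\pi G_r^2\to a^{2r}/r!$.

*Proof.* Put $Y_k=\sum_xw_{x,\sigma x}^k$. By Hoeffding's theorem, $Y_1$ converges in law to $aN$.

Let $b$ be a matrix with zero row sums and entries at most $1/2$ in absolute value. The permanent inequality, with $e^u\le1+u+u^2$ for $|u|\le1$, gives
$$\mathbb E_\pi\cosh\Big(\sum_xb_{x,\sigma x}\Big)\le\exp\big(2\|b\|_{\rm HS}^2/n\big).$$
Taking $b=w$ shows that all moments of $Y_1$ are bounded. Next take $b_{xy}=w_{xy}^2-\frac1n\sum_zw_{xz}^2$. By (21), $\|b\|_{\rm HS}^2/n\to0$, so $Y_2\to a^2$ in every $L^p$ with $p<\infty$. For $k\ge3$ we have $|Y_k|\le(\max|w_{xy}|)^{k-2}Y_2$, which tends to 0 in every such $L^p$.

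By Newton's identities, $G_r$ is the coefficient of $z^r$ in $\exp\big(\sum_k(-1)^{k-1}Y_kz^k/k\big)$. This is a fixed polynomial in $Y_1,\dots,Y_r$. It therefore converges to the coefficient of $z^r$ in $e^{zaN-z^2a^2/2}$, jointly in $r\le M$ and with all moments. ∎

**Lemma 10.** For each fixed $r\ge1$, $\mathbb E_\pi(F_{t,r}-G_r)^2\to0$.

*Proof.* Let $D$ and $P$ be the orthogonal projections of $\ell^2(V^r)$ onto $\ell^2(\Omega_r)$ and $\mathcal H_r$. Both commute with $S_n$. With the convention $\sigma\delta_x=\delta_{\sigma x}$,
$$G_r(\sigma)=\frac{n^r}{r!}\operatorname{Tr}(A^{\otimes r}\sigma D).$$
Its level-$r$ component is obtained by replacing $D$ by $P$. In every representation the mean of $\sigma_t$ is $e^{-tL}$. Hence
$$\mathbb E_\pi[F_{t,r}G_r]=\frac{n^r}{r!}\operatorname{Tr}(A^{\otimes r}e^{-tL}P)=\frac{n^r}{r!}\sum_\phi e^{-t\gamma_\phi}\langle P\phi,e^{-tL}P\phi\rangle.\tag{22}$$
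Here $\phi=\phi_{j_1}\otimes\dots\otimes\phi_{j_r}$ runs over products of orthonormal eigenvectors of $Q$ with eigenvalues in $(0,K]$, and $\gamma_\phi=\sum_i\gamma_{j_i}\le rK$.

We first show that $P\phi$ is close to $\phi$. By (12) and a union bound over pairs of equal coordinates,
$$\|\phi-D\phi\|^2\le\tbinom r2\beta.$$
Let $g=(D-P)\phi$. It has components only at levels at most $r-1$. These irreducibles all occur in $\ell^2(V^{r-1})$, so (5) gives $\langle g,\Delta(I-E)g\rangle\le(r-1)\|g\|^2$. On the other hand, (6) gives
$$\langle g,\Delta(I-E)g\rangle\ge\Big(r-\frac{r^2}n\Big)\|g\|^2-\sum_i\|E^{(i)}g\|^2.$$
Since $E^{(i)}\phi=E^{(i)}P\phi=0$, we have $E^{(i)}g=E^{(i)}(D\phi-\phi)$. Combining these facts,
$$(1-r^2/n)\|g\|^2\le r\tbinom r2\beta.$$
Thus $q_\phi:=\|P\phi\|^2=1-O_r(\beta)$, uniformly in $\phi$.

As $L\ge0$ commutes with $P$, (5) gives $\langle P\phi,LP\phi\rangle\le\langle\phi,L\phi\rangle\le\gamma_\phi$. By Jensen's inequality and $t\beta\to0$,
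$$\langle P\phi,e^{-tL}P\phi\rangle\ge q_\phi e^{-t\gamma_\phi/q_\phi}=(1-o(1))e^{-t\gamma_\phi},$$
uniformly in $\phi$. Substituting in (22) and using (21),
$$\liminf_n\mathbb E_\pi[F_{t,r}G_r]\ge a^{2r}/r!.$$
By Proposition 7 and Lemma 9, both $\mathbb E_\pi F_{t,r}^2$ and $\mathbb E_\pi G_r^2$ are at most $a^{2r}/r!+o(1)$. Expanding the square proves the lemma. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Suppose first that $a(t_n)\to a\in(0,\infty)$. By Lemmas 9 and 10, the main term in (2) converges to
$$\tfrac12\,\mathbb E\Big|\sum_{r=1}^M\frac{a^r}{r!}{\rm He}_r(N)\Big|.$$
Let $M\to\infty$. The Hermite series converges in $L^2$, and Proposition 7 removes the error term. Hence
$$d(t_n)\to\tfrac12\,\mathbb E\big|e^{aN-a^2/2}-1\big|=2\Phi(a/2)-1.$$

The function $d(t)$ is nonincreasing, and $a(t)$ decreases continuously from $\sqrt{n(n-1)}$ to $0$. The limit is continuous in $a$ and increases from 0 to 1. Convergence at each fixed $a$ therefore implies uniform convergence in $t$.

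For $u\ge0$ we have $a(t+u)\le e^{-u/t_{\rm rel}}a(t)$, which gives the window. The lower bound on $t_*$ follows from $a(t)^2\ge ne^{-2t/t_{\rm rel}}$. Finally, $\operatorname{Tr}p_{t_{\rm unif}}\le2$ gives $a(t_{\rm unif}/2)^2\le n$, which gives the upper bound. ∎

**Proof of Corollary 2.** The path on $\ell$ sites has eigenvalues $4\sin^2(\pi j/(2\ell))$ for $0\le j<\ell$. The cycle has eigenvalues $4\sin^2(\pi j/\ell)$ for $-\ell/2<j\le\ell/2$. In both cases the eigenvalue with index $j$ is at least $(4j^2/\pi^2)\gamma_1$, and the standard unit eigenvectors have entries bounded by $\sqrt{2/\ell}$.

The heat kernel of the product factorises. So there is an absolute constant $C$ such that
$$np_t(x,x)\le(1+Ce^{-\gamma_1t})^k\qquad(t\ge t_{\rm rel}).$$
Thus $t_{\rm unif}=O(t_{\rm rel}\log(2k))$. Since $k\le\log_2n$, condition (1) holds for large $n$.

At the stated time, $e^{-2\gamma_1t}=e^{-2c}/(mn)$. The same eigenvalue bounds give
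$$a(t)^2=n\Big[\Big(1+(1+o(1))\frac mk\,e^{-2\gamma_1t}\Big)^k-1\Big]\to e^{-2c}.$$
Now apply Theorem 1. ∎
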